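\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{open}{Open Problem}

\newcommand{\B}{\{0,1\}}
\newcommand{\AND}{\mathtt{AND}}
\newcommand{\OR}{\mathtt{OR}}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\Q}{Q}
\DeclareMathOperator{\Cert}{C}
\DeclareMathOperator{\UC}{UC}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Row}{Row}
\DeclareMathOperator{\Col}{Col}
\newcommand{\Dcc}{\D^{\mathrm{cc}}}

\begin{document}

\title{Decision Tree Depth versus Degree for Monotone Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every monotone Boolean function $f$ has a decision tree of depth at most
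$\deg(f)^2$. We show that the exponent $2$ is optimal. We construct monotone
functions on $n$ bits which require $n^{1-o(1)}$ deterministic queries, but
whose degree, subcube partition complexity, and exact quantum query complexity
are all $n^{1/2+o(1)}$. For each of these three measures, this determines the
exponent of the largest possible gap from deterministic query complexity on
monotone functions. To our knowledge, the best previous exponent was
$\log_3 4\approx 1.26$.

As a consequence, the exponent in the $O(\log^2\rank)$ communication bound of
Lov\'asz and Saks for monotone AND-functions is also optimal. We further show
that the topological method of Kahn, Saks, and Sturtevant can underestimate
decision tree depth almost quadratically.
\end{abstract}

{\footnotesize\tableofcontents}
\clearpage

\section{Introduction}

\subsection{Monotone functions}

The degree $\deg(f)$ of a Boolean function $f\colon\B^n\to\B$, viewed as a real
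multilinear polynomial, is a lower bound on its deterministic query complexity
$\D(f)$. The two measures are polynomially related \cite{NS94}, and the best
exponent in this relation is known to lie between $2$ \cite{GPW18} and $3$
\cite{Mid04}.

A function is \emph{monotone} if changing an input bit from $0$ to $1$ never
decreases its value. Such functions obey a quadratic bound, for a simple reason.
A minimal certificate of size $k$ for a monotone function gives a restriction
equal to $\AND_k$ or $\OR_k$. These two functions have degree $k$ and exact
quantum query complexity $k$ \cite{BBC+01}. Since $\D(f)\le\Cert(f)^2$, where
$\Cert$ is certificate complexity (see \cite{BW02}), every monotone $f$
satisfies
\begin{equation}\label{eq:upper}
\D(f)\le\deg(f)^2\le\UC(f)^2
\qquad\text{and}\qquad
\D(f)\le\Q_E(f)^2 .
\end{equation}
Here $\Q_E$ is exact quantum query complexity and $\UC$ is subcube partition
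complexity, also called two-sided unambiguous certificate complexity. The bound
in terms of $\Q_E$ appears in \cite{BCWZ99}, and the bound in terms of degree
was extended to functions of bounded alternation in \cite{CPS22}.

There is a parallel statement in communication complexity. For a Boolean
function $h$, let $h_\wedge(x,y)=h(x\wedge y)$, where the AND is taken bitwise.
Lov\'asz and Saks \cite{LS93} (see also \cite{BW01}) proved the log-rank
conjecture for $h_\wedge$ whenever $h$ is monotone, in the form
\begin{equation}\label{eq:LS}
\Dcc(h_\wedge)=O\bigl(\log^2\rank(h_\wedge)\bigr).
\end{equation}
These bounds date from the 1980s and 1990s, and they leave the following
question.

\begin{open}\label{problem:main}
Can the exponent $2$ in \eqref{eq:upper} or in \eqref{eq:LS} be lowered?
\end{open}

\subsection{Known separations}

The usual example for the tightness of $\D(f)\le\Cert(f)^2$ is the AND-OR tree.
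It is monotone, and it gives a nearly quadratic speedup for \emph{zero-error}
quantum algorithms \cite{BCWZ99}. However, it has full degree, so it does not
bear on Open Problem~\ref{problem:main}.

Without monotonicity, all the gaps in question are known to be at least
essentially quadratic. This was shown for degree and log-rank by G\"o\"os,
Pitassi, and Watson \cite{GPW18}, for $\Q_E$ by Ambainis et al.\ \cite{ABB+17},
and for $\UC$ by Ambainis, Kokainis, and Kothari \cite{AKK16}. More recently,
$\Q_E$ was separated almost quadratically from certificate complexity
\cite{AIK26} and from randomized query complexity \cite{CKM+26,Ye26}. The main
tools in this area are pointers and cheat sheets \cite{ABK16}. Both rely on
rejecting inputs that do not match a prescribed pattern of zeros and ones, which
is not a monotone operation.

The best monotone example that we know of is the recursive composition of
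\[
\bigl(x_1\wedge(x_2\vee x_3\vee x_4)\bigr)\vee(x_2\wedge x_3\wedge x_4),
\]
studied by Kothari, Racicot-Desloges, and Santha \cite{KRS15}. With $k$ levels
it has $\D=4^k$ and $\deg=\UC=3^k$, giving the exponent $\log_3 4\approx1.26$.
Since $\deg(f)\le2\Q_E(f)$ \cite{BBC+01}, a larger exponent for $\Q_E$ requires
a larger exponent for degree.

\subsection{Our results}

We answer Open Problem~\ref{problem:main} in the negative. A single family of
functions handles all three query measures.

\begin{theorem}\label{thm:main}
For infinitely many $n$, there is a monotone function $f\colon\B^n\to\B$ such
that
\[
\D(f)\ge n/K,\qquad
\deg(f)\le\UC(f)\le K\sqrt n,\qquad
\Q_E(f)\le K\sqrt n,
\]
where $K=2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$.
\end{theorem}

Thus $\D(f)$ is at least the $(2-o(1))$-th power of each of $\deg(f)$, $\UC(f)$,
and $\Q_E(f)$, and by \eqref{eq:upper} no monotone family achieves a larger
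exponent. In particular, quantum algorithms that always answer correctly can
achieve an almost quadratic speedup on a monotone function. The proof of
Theorem~\ref{thm:main} is self-contained apart from basic facts about quantum
circuits.

\paragraph{Communication complexity.}
Composing with a monotone version of the index function gives the corresponding
result for \eqref{eq:LS}.

\begin{corollary}\label{cor:cc}
There is a family of monotone functions $h$, with $\rank(h_\wedge)\to\infty$,
such that
\[
\Dcc(h_\wedge)\ge\bigl(\log\rank(h_\wedge)\bigr)^{2-o(1)}.
\]
\end{corollary}

The log-rank exponent of monotone AND-functions is therefore exactly $2$.

\paragraph{The topological method.}
The $0$-inputs of a monotone function $g$, viewed as sets, form a simplicial
complex $\Delta_g$. Kahn, Saks, and Sturtevant \cite{KSS84} showed that if $g$
is non-constant and $\Delta_g$ is not collapsible, then $\D(g)$ equals the
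number of variables of $g$. One can therefore prove $\D(f)\ge k$ by finding a
restriction of $f$ to $k$ variables whose complex is not collapsible. The
$\AND$ and $\OR$ restrictions mentioned above always achieve
$k\ge\sqrt{\D(f)}$. For our functions, no restriction does much better.

\begin{corollary}\label{cor:top}
Let $f$ and $K$ be as constructed in Theorem~\ref{thm:main}. If $g$ is a
non-constant restriction of $f$ with more than $K\sqrt n$ free variables, then
$\Delta_g$ is collapsible.
\end{corollary}

Our lower bound is for deterministic algorithms. We leave open whether the
randomized query complexity of a monotone function can be nearly quadratic in
its degree.

\subsection{Our techniques}

\paragraph{Improper symbols.}
The familiar way to feed arbitrary data to a monotone function is to encode each
bit as $01$ or $10$. The function must then also deal with the pairs $00$ and
$11$, which we denote by $\bot$ and $\top$ and call \emph{improper}. We build a
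monotone gadget whose inputs and output are either proper symbols from a large
alphabet or improper symbols, and we compose it recursively.

Ignoring logarithmic factors, the gadget has $m^2$ input cells and three
properties. A deterministic algorithm needs $m^2$ queries to evaluate it. Each
proper output has unambiguous certificates consisting of $m$ proper cells.
Finally, it has a decision tree which may read all the cells, but which sees
only $m$ improper symbols. After $k$ levels of composition, the sizes $p_k$ and
$e_k$ of unambiguous certificates for proper and improper outputs satisfy
\[
p_k\lesssim m\,p_{k-1},\qquad e_k\lesssim m^2p_{k-1}+m\,e_{k-1}.
\]
The cost of reading all the cells does not compound, so both quantities grow
roughly as $m^k$, while $\D$ grows as $m^{2k}$.

This way of amortizing an expensive symbol is due to \cite{AKK16}. A recurrence
of the same shape, with a cheap evaluation of every child and an expensive
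evaluation of a few, is used in \cite{AB26} to obtain Las Vegas algorithms for
recursively composed functions. Composing gadgets with large output alphabets,
so that the alphabet is paid for only once, goes back to \cite{Goo15}. What is
new here is a \emph{monotone} gadget with these three properties.

\paragraph{A sieve and a secret-shared tournament.}
To limit the number of improper symbols seen, we use a sieve on an $m\times m$
matrix. It deletes a row on seeing $\bot$, deletes a column on seeing $\top$,
and skips cells in deleted lines. It sees fewer than $2m$ improper symbols, it
leaves a submatrix with only proper entries, and its outcome depends
monotonically on the input.

The sieve suits certificates made of a row and a column. On a single matrix,
such certificates are too easy to find. We therefore use $O(\log m)$ matrices
and $m^2$ \emph{players}, each of whom owns a row and a column in every matrix.
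The outcome of a match between two players is the XOR of shares stored where
their lines cross, and a proper output requires a player who wins every match.
When the lines are assigned at random, any $m^2/4$ cells determine only a
limited number of pairwise disjoint matches. This allows an adversary to keep
many players undefeated.

\paragraph{Exact quantum algorithms.}
We also require the winner's name to appear in exactly a quarter of the cells of
one of its rows. Reading a column then gives a short list of candidates, which
can be reduced to one by a knockout. This succeeds for exactly a quarter of the
columns, so one Grover iteration finds a good column with certainty. This part
follows the use of back pointers in \cite{ABB+17}; a similar list-and-knockout
procedure appears in \cite{BK26}.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and logarithms are to base $2$. Products of
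partially ordered sets are ordered coordinatewise. A map $F$ between partially
ordered sets is monotone if $x\le y$ implies $F(x)\le F(y)$.

\subsection{Decision trees and subcube partitions}

We need the standard notions \cite{BW02} for maps $F\colon X^n\to Y$, where $X$
and $Y$ are arbitrary finite sets. A query returns one coordinate of the input,
and $\D(F)$ is the least depth of a decision tree computing $F$. For
$G\colon Y^k\to W$, the composition $G\circ F\colon X^{nk}\to W$ applies $F$ to
$k$ disjoint blocks and applies $G$ to the results.

\begin{definition}[Subcube partitions]
A \emph{subcube} of $X^n$ is the set obtained by fixing the values of some
coordinates, and its \emph{width} is the number of fixed coordinates. A
\emph{subcube partition for $F$} is a partition of $X^n$ into subcubes, called
\emph{parts}, on each of which $F$ is constant. We let $\UC(F)$ be the least $d$
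such that $F$ has a subcube partition whose parts all have width at most $d$.
\end{definition}

A Boolean function $f$ is the sum of the indicators of the parts on which it
equals $1$, so $\deg(f)\le\UC(f)$. The next definition is needed only for
Corollary~\ref{cor:top}.

\begin{definition}[Ordered partitions]
Suppose $X$ is partially ordered. A subcube partition of $X^n$ is
\emph{ordered} if its parts are listed in such a way that, whenever $x\le y$,
the part containing $x$ comes no later than the part containing $y$.
\end{definition}

\subsection{Exact quantum algorithms}

For $F\colon\B^n\to Y$, let $\Q_E(F)$ be the least worst-case number of queries
of a quantum algorithm that outputs $F(x)$ with probability $1$ on every $x$.
Allowing intermediate measurements and classical control does not change this
number. We use two standard facts.

First, by running an exact algorithm, copying its answer, and running it
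backwards, we can simulate a quantum query to the string
$(F(x^1),\dots,F(x^k))$ exactly, using $2\Q_E(F)$ queries to the blocks
$x^1,\dots,x^k$. Second, if exactly a quarter of the elements of $[m]$ are
marked, then one Grover iteration finds a marked element with certainty
\cite{BBHT98}. The iteration uses one call to the map that negates the
amplitudes of the marked elements.

\subsection{Communication complexity}

For a two-party function, $\Dcc$ denotes deterministic communication complexity
and $\rank$ denotes the real rank of its matrix. The index function
$\mathtt{IND}_M\colon[M]\times\B^M\to\B$ is defined by
$\mathtt{IND}_M(a,y)=y_a$. We use the following lifting theorem for
Corollary~\ref{cor:cc}.

\begin{theorem}[\cite{RM99,GPW18}]\label{thm:lifting}
Let $f\colon\B^n\to\B$ and $M=n^{20}$. If Alice holds the $n$ indices and Bob
holds the $n$ strings, then
$\Dcc(f\circ\mathtt{IND}_M)=\Omega(\D(f)\log n)$.
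\end{theorem}

\section{Monotone maps with improper symbols}

\subsection{Basic properties}

\begin{definition}[Proper and improper symbols]
For a nonempty finite set $\Sigma$, let
$\widehat\Sigma=\Sigma\cup\{\bot,\top\}$. We order this set so that
$\bot<\sigma<\top$ for all $\sigma\in\Sigma$ and distinct elements of $\Sigma$
are incomparable. The elements of $\Sigma$ are called \emph{proper}, and $\bot$
and $\top$ are called \emph{improper}.
\end{definition}

The set $\widehat\Sigma$ is a lattice. As usual, the empty join is $\bot$ and
the empty meet is $\top$. We will often use the fact that two comparable proper
symbols are equal. For example, it allows a monotone computation to branch
arbitrarily on a proper value, provided that it stops on an improper one.

\begin{lemma}[Branching]\label{lem:branch}
Let $P$ be partially ordered. Let $G\colon P\to\widehat\Sigma$ be monotone, and
for each $\sigma\in\Sigma$ let $H_\sigma\colon P\to\widehat\Gamma$ be monotone.
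Then the following map $F\colon P\to\widehat\Gamma$ is monotone:
\[
F(x)=\begin{cases}
G(x)&\text{if $G(x)$ is improper,}\\
H_{G(x)}(x)&\text{if $G(x)$ is proper.}
\end{cases}
\]
\end{lemma}

\begin{proof}
Let $x\le y$. If $G(x)=\bot$ then $F(x)=\bot$, and if $G(y)=\top$ then
$F(y)=\top$. In both cases $F(x)\le F(y)$. Otherwise
$\bot<G(x)\le G(y)<\top$, so $G(x)$ and $G(y)$ are the same proper symbol
$\sigma$. Then $F(x)=H_\sigma(x)\le H_\sigma(y)=F(y)$.
\end{proof}

\begin{definition}[Scan]
The \emph{scan} of a map $\varphi\colon\Sigma^k\to\widehat\Gamma$ is the map
$\widehat\Sigma^k\to\widehat\Gamma$ that sends $x$ to its first improper symbol
if it has one, and to $\varphi(x)$ otherwise.
\end{definition}

\begin{corollary}\label{cor:scan}
The scan of any map is monotone.
\end{corollary}

\begin{proof}
Use induction on $k$. For $k=0$ the scan is constant. For $k\ge1$, apply
Lemma~\ref{lem:branch} with $G(x)=x_1$ and with $H_\sigma$ the scan of
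$\varphi(\sigma,\cdot)$ on the remaining coordinates.
\end{proof}

\subsection{The sieve}

\begin{definition}[Sieve]
The \emph{sieve} is the following procedure on a matrix
$x\in\widehat\Sigma^{m\times m}$. Initially all rows and columns are present.
Visit the cells $(a,b)$ in lexicographic order. If row $a$ or column $b$ has
been deleted, skip the cell. Otherwise read $x_{ab}$, delete row $a$ if
$x_{ab}=\bot$, and delete column $b$ if $x_{ab}=\top$. Let $\Row(x)$ and
$\Col(x)$ be the sets of rows and columns present at the end.
\end{definition}

\begin{lemma}\label{lem:sieve}
The sieve has the following properties.
\begin{enumerate}
\item It reads at most $2m-1$ improper symbols.
\item Every cell in $\Row(x)\times\Col(x)$ is read, and is proper.
\item A row or column with only proper entries is never deleted.
\item If $x\le y$, then $\Row(x)\subseteq\Row(y)$ and
$\Col(x)\supseteq\Col(y)$.
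\end{enumerate}
\end{lemma}

\begin{proof}
Each improper symbol read deletes one line. When the last one is read, some row
and some column are still present, so at most $2m-2$ lines were deleted earlier.
This proves the first item. The next two follow directly from the definition.

For the last item, run the sieve on $x$ and $y$ side by side. We show that the
two inclusions hold after every step. They hold at the start, so consider the
step at a cell $(a,b)$.

The inclusion of rows can fail only if the run on $y$ deletes row $a$ at this
step. In that case $y_{ab}=\bot$, so $x_{ab}=\bot$. Also column $b$ is present
in the run on $y$, and hence in the run on $x$. So the run on $x$ deletes row
$a$ now, unless it has already done so.

The inclusion of columns can fail only if the run on $x$ deletes column $b$ at
this step. In that case $x_{ab}=\top$, so $y_{ab}=\top$. Also row $a$ is present
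in the run on $x$, and hence in the run on $y$. So the run on $y$ deletes column
$b$ now, unless it has already done so.
\end{proof}

\subsection{Adversaries and composition}

Our lower bound uses adversaries that keep every proper output available.

\begin{definition}[Hardness]
Let $T$ be a positive integer. A map $F\colon X^n\to\widehat\Gamma$ is
\emph{$T$-hard} if there is a strategy for answering queries with the following
guarantee: after any sequence of fewer than $T$ queries, and for every
$\gamma\in\Gamma$, some $x\in X^n$ agrees with all the answers and has
$F(x)=\gamma$.
\end{definition}

We may assume that no coordinate is queried twice.

\begin{lemma}\label{lem:hardcomp}
Suppose that $F\colon\B^n\to\widehat\Sigma$ is $T$-hard, and that the
restriction of $G\colon\widehat\Sigma^k\to\widehat\Gamma$ to $\Sigma^k$ is
$T'$-hard. Then $G\circ F$ is $TT'$-hard.
\end{lemma}

\begin{proof}
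In each block, answer the first $T-1$ queries using the strategy for $F$. When a
block receives its $T$-th query, ask the strategy for $G$ for the value
$\sigma\in\Sigma$ of the corresponding coordinate. Fix the block to a string
that agrees with the earlier answers and has $F$-value $\sigma$. Answer this
query, and all later queries to the block, from that string.

After fewer than $TT'$ queries, fewer than $T'$ blocks have been fixed. Given
$\gamma\in\Gamma$, there is therefore some $z\in\Sigma^k$ with $G(z)=\gamma$
that agrees with the values of the fixed blocks. Every other block has received
fewer than $T$ queries, so it can be completed to take the value prescribed by
$z$.
\end{proof}

\section{The tournament gadget}\label{sec:gadget}

Throughout this section, fix an integer $s\ge2$ and set
\[
m=2^s,\qquad r=4s+1,\qquad N=m^2,\qquad t=m^2/4,\qquad w=2rm.
\]

\subsection{Players and winners}

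The inputs to the gadget are indexed by the set of \emph{cells}
$Z=[r]\times[m]\times[m]$. We view $(\ell,a,b)$ as the cell in row $a$ and
column $b$ of \emph{layer} $\ell$. There are $N$ \emph{players}, and each player
$i\in[N]$ has a code $c_i\in[m]^r$, to be chosen below. For an ordered pair
$(i,j)$ of distinct players, let
\[
I(i,j)=\{(\ell,c_i(\ell),c_j(\ell)):\ell\in[r]\}.
\]
The \emph{support} of player $i$ is
\[
Z_i=\{(\ell,a,b)\in Z: a=c_i(\ell)\text{ or }b=c_i(\ell)\}.
\]
It has $r(2m-1)\le w$ cells, and it contains $I(i,j)$ and $I(j,i)$ for all
$j\ne i$. It also contains row $c_i(1)$ of layer $1$, which we call the
\emph{home row} of $i$.

\begin{lemma}\label{lem:codes}
The codes can be chosen so that the following hold.
\begin{enumerate}
\item Each row of layer $1$ is the home row of exactly $m$ players.
\item If $i_1,j_1,\dots,i_t,j_t$ are $2t$ distinct players, then
$I(i_1,j_1)\cup\dots\cup I(i_t,j_t)$ has more than $t$ cells.
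\end{enumerate}
\end{lemma}

\begin{proof}
Fix the values $c_i(1)$ so that the first item holds. Choose all values
$c_i(\ell)$ with $\ell\ge2$ independently and uniformly from $[m]$.

Fix a set $S$ of $t$ cells and a sequence of $2t$ distinct players. The set $S$
contains at most a quarter of each layer. For $\ell\ge2$ and $k\in[t]$, the
cells $(\ell,c_{i_k}(\ell),c_{j_k}(\ell))$ are independent, and each is uniform
in its layer. They all lie in $S$ with probability at most
$4^{-(r-1)t}=m^{-8t}$.

There are at most $(rm^2)^t$ choices for $S$ and at most $N^{2t}=m^{4t}$ choices
for the players. The second item therefore fails with probability at most
$(r/m^2)^t$. This is less than $1$, since $4s+1<4^s$ for $s\ge2$.
\end{proof}

Fix such codes. Given a nonempty finite output alphabet $\Gamma$, the input
alphabet of the gadget is
\[
\Gamma^+=\B^{N\times N}\times\{0,1,\dots,N\}\times\Gamma .
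\]
For the rest of this section, write $\Sigma=\Gamma^+$. A proper symbol thus
consists of a one-bit \emph{share} for each ordered pair of players, a
\emph{name}, and a \emph{label}. If $x\in\widehat\Sigma^Z$ is proper on
$I(i,j)$, let $\beta_x(i,j)$ be the XOR of the $(i,j)$-shares of the cells in
$I(i,j)$.

\begin{definition}[Winner]
Player $i$ is a \emph{winner} of $x\in\widehat\Sigma^Z$ if
\begin{enumerate}
\item all cells of $Z_i$ are proper,
\item $\beta_x(i,j)=1$ and $\beta_x(j,i)=0$ for all $j\ne i$, and
\item exactly $m/4$ cells in the home row of $i$ have the name $i$.
\end{enumerate}
The \emph{prize} is the label of the first of these $m/4$ cells.
\end{definition}

Whether $i$ is a winner, and with which prize, depends only on the cells in
$Z_i$. An input has at most one winner, since distinct winners $i$ and $j$ would
require both $\beta_x(i,j)=1$ and $\beta_x(i,j)=0$.

\subsection{A monotone extension}

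The gadget will output the prize when there is a winner. On all other inputs it
must choose between $\bot$ and $\top$, monotonically and without reading many
improper symbols.

Given $x\in\widehat\Sigma^Z$, run the sieve on each layer $x^\ell$, and let
\begin{align*}
A(x)&=\{i\in[N]:c_i(\ell)\in\Row(x^\ell)\text{ for all }\ell\},\\
B(x)&=\{j\in[N]:c_j(\ell)\in\Col(x^\ell)\text{ for all }\ell\}.
\end{align*}
If $i\in A(x)$ and $j\in B(x)$ are distinct, then by Lemma~\ref{lem:sieve} the
cells of $I(i,j)$ have been read and are proper. So for all
$(i,j)\in A(x)\times B(x)$ we may define an element of $\widehat{[N]}$ by
\[
M_x(i,j)=\begin{cases}
i&\text{if }i=j,\\
\top&\text{if }i\ne j\text{ and }\beta_x(i,j)=1,\\
\bot&\text{if }i\ne j\text{ and }\beta_x(i,j)=0.
\end{cases}
\]
Taking joins and meets in the lattice $\widehat{[N]}$, set
\[
V(x)=\bigvee_{i\in A(x)}\ \bigwedge_{j\in B(x)}M_x(i,j).
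\]
Note that $V(x)$ is determined by the cells that the sieves read.

\begin{lemma}\label{lem:V}
The map $V$ is monotone. If $i$ is the winner of $x$, then $V(x)=i$.
\end{lemma}

\begin{proof}
Let $x\le y$. By Lemma~\ref{lem:sieve}, we have $A(x)\subseteq A(y)$ and
$B(x)\supseteq B(y)$. For distinct $i\in A(x)$ and $j\in B(y)$, both $x$ and $y$
are therefore proper on $I(i,j)$. Since $x\le y$, they are equal there. It
follows that $M_x$ and $M_y$ agree on $A(x)\times B(y)$, and so
\[
V(x)\le\bigvee_{i\in A(x)}\bigwedge_{j\in B(y)}M_x(i,j)
=\bigvee_{i\in A(x)}\bigwedge_{j\in B(y)}M_y(i,j)\le V(y).
\]

Now let $i$ be the winner of $x$. The rows and columns that make up $Z_i$ are
proper, so $i\in A(x)\cap B(x)$. In row $i$ of $M_x$, the diagonal entry is $i$
and all other entries are $\top$, so the meet of this row is $i$. Every other
row has the entry $\bot$ in column $i$, so its meet is $\bot$. Hence $V(x)=i$.
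\end{proof}

\begin{definition}[The gadget]\label{def:gadget}
The map $\Phi_\Gamma\colon\widehat\Sigma^Z\to\widehat\Gamma$ is computed as
follows.
\begin{enumerate}
\item Run the sieves and compute $V(x)$. If it is improper, output it.
\item Otherwise let $i=V(x)$, and go through the cells of $Z_i$ in lexicographic
order. On reaching an improper symbol, stop and output it.
\item If all of $Z_i$ is proper, output the prize if $i$ is a winner, and output
$\bot$ if it is not.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:gadget}
The gadget has the following properties.
\begin{enumerate}
\item $\Phi_\Gamma$ is monotone.
\item $\Phi_\Gamma(x)$ is proper if and only if $x$ has a winner, and in that
case it equals the prize.
\item $\Phi_\Gamma$ has a decision tree that reads each cell at most once and
reads at most $w$ improper symbols on every input.
\end{enumerate}
\end{lemma}

\begin{proof}
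For fixed $i$, the last two steps of Definition~\ref{def:gadget} compute the
scan of a map on $\Sigma^{Z_i}$, which is monotone by Corollary~\ref{cor:scan}.
The first item now follows from Lemma~\ref{lem:branch} with $G=V$.

A proper output is produced only as the prize of a winner. Conversely, if $i$ is
a winner, then $V(x)=i$ and $Z_i$ is proper, so the output is the prize.

For the last item, use the procedure in Definition~\ref{def:gadget}, remembering
the cells already read. The sieves read at most $r(2m-1)$ improper symbols, and
the second step reads at most one more. The total is at most $2rm=w$.
\end{proof}

\begin{lemma}\label{lem:gadgetpartition}
There is an ordered subcube partition for $\Phi_\Gamma$ with the following
properties. Every part with a proper output fixes at most $w$ cells, all to
proper symbols. Every part with an improper output fixes at most $w$ cells to
improper symbols.
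\end{lemma}

\begin{proof}
Each leaf of the decision tree of Lemma~\ref{lem:gadget} is a subcube. Take as
parts the leaves with output $\bot$ or $\top$. These partition the inputs that
have no winner. In addition, for each player $i$ and each assignment to $Z_i$
that makes $i$ a winner, take the subcube given by this assignment. Since
winners are unique, these \emph{winning subcubes} partition the remaining
inputs. The stated bounds follow from $|Z_i|\le w$ and Lemma~\ref{lem:gadget}.

List the parts in three groups: first the $\bot$-leaves, then the winning
subcubes, and then the $\top$-leaves. The winning subcubes may be in any order.
Within the other two groups, sort the leaves lexicographically by their
sequences of answers, using a linear extension of the order on $\widehat\Sigma$.

Let $x\le y$. Since $\Phi_\Gamma$ is monotone, the group of $x$ comes no later
than that of $y$. If $x$ and $y$ lie in different leaves of one group, their
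paths split at a cell $z$ with $x_z<y_z$, so the leaf of $x$ comes first. If
both have winners, then $V(x)\le V(y)$ shows that they have the same winner $i$.
They are then both proper on $Z_i$, hence equal on $Z_i$, and so they lie in the
same part.
\end{proof}

\subsection{The cost of finding the winner}

We first show that a deterministic algorithm must make many queries, even when
every cell is proper.

\begin{lemma}\label{lem:gadgethard}
The restriction of $\Phi_\Gamma$ to $\Sigma^Z$ is $t$-hard.
\end{lemma}

\begin{proof}
Call an ordered pair $(i,j)$ of distinct players \emph{closed} if every cell of
$I(i,j)$ has been queried. The answers determine the value $\beta(i,j)$ of each
closed pair. The adversary keeps a shrinking set of \emph{active} players, which
is initially $[N]$, and maintains the following invariant:
\begin{quote}
for every closed pair $(i,j)$, we have $\beta(i,j)=1$ if $i$ is active, and
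$\beta(i,j)=0$ if $j$ is active.
\end{quote}

When a cell $z$ is queried, the adversary goes through the pairs closed by this
query, one at a time. If both players of a pair are still active, it deactivates
both and records the pair as a \emph{clash}. Afterwards, each newly closed pair
contains at most one active player.

The adversary then chooses the symbol in $z$. For each newly closed pair
$(i,j)$, it sets the $(i,j)$-share so that $\beta(i,j)=1$ if $i$ is active and
$\beta(i,j)=0$ otherwise. These choices do not interfere, because different
ordered pairs have different shares. The name is $0$, and the label and the
remaining shares are arbitrary. This preserves the invariant.

Suppose that fewer than $t$ cells have been queried. No player belongs to two
clashes, and every clash is closed. By Lemma~\ref{lem:codes} there are fewer
than $t$ clashes, so fewer than $2t=N/2$ players are inactive. Moreover, fewer
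than $t/(3m/4)=m/3$ rows of layer $1$ contain more than $3m/4$ queried cells.
These are the home rows of fewer than $N/3$ players. Hence some active player
$i$ has at least $m/4$ unqueried cells in its home row.

Given $\gamma\in\Gamma$, complete the input with proper symbols as follows. By
the invariant, all closed pairs involving $i$ have the values required of a
winner. For each other ordered pair involving $i$, at least one of its $r$
shares is still unset, so we can give it the required value too. Finally, give
the name $i$ and the label $\gamma$ to exactly $m/4$ unqueried cells in the home
row of $i$, and give all other cells the name $0$. Then $i$ is the winner and
the prize is $\gamma$.
\end{proof}

On the other hand, the winner is easy to find if we are told a column in which
its name appears. Call $b\in[m]$ \emph{good} for $x$ if $x$ has a winner $i$ and
the cell $(1,c_i(1),b)$ has the name $i$. There are exactly $m/4$ good values if
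$x$ has a winner, and none otherwise.

\begin{lemma}\label{lem:search}
For each $b\in[m]$, there is a deterministic algorithm $E_b$ that outputs the
prize if $b$ is good for $x$, and outputs a special symbol $*$ otherwise. It
makes at most $2w$ queries to $x\in\widehat\Sigma^Z$, and it treats the answers
$\bot$ and $\top$ identically.
\end{lemma}

\begin{proof}
Read column $b$ of layer $1$. The distinct nonzero names in its proper cells
form a list of at most $m$ candidates. If the list is empty, output $*$.

While there are two distinct candidates $i$ and $j$, read $I(i,j)$. If these
cells are all proper and $\beta_x(i,j)=1$, discard $j$. Otherwise discard $i$.
A winner is never discarded: the first case occurs if $i$ is a winner, and the
second occurs if $j$ is a winner.

When one candidate $i$ remains, read $Z_i$. If $i$ is a winner and the cell
$(1,c_i(1),b)$ has the name $i$, output the prize. Otherwise output $*$.

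If $b$ is good, the winner is on the initial list, so the output is the prize.
If $b$ is not good, the output is $*$. The number of queries is at most
$m+rm+w\le2w$.
\end{proof}

\section{Separations for monotone functions}

\subsection{The recursive construction}

Keep the parameters of Section~\ref{sec:gadget}, and fix a number of levels
$L\ge1$. Define alphabets by $\Gamma_L=\B$ and $\Gamma_{k-1}=\Gamma_k^+$ for
$k=L,\dots,1$. Let $\lambda=\lceil\log|\Gamma_0|\rceil$ and $n_0=2\lambda$.
Since
\[
\log|\Gamma^+|=N^2+\log(N+1)+\log|\Gamma|\le2m^4+\log|\Gamma|,
\]
we have $\lambda\le1+2Lm^4$, and hence $n_0\le6Lm^4$.

The map $00\mapsto\bot$, $01\mapsto0$, $10\mapsto1$, $11\mapsto\top$ is an
isomorphism of partial orders from $\B^2$ to $\widehat{\B}$. Use it to identify
$\B^{n_0}$ with $\widehat{\B}^{\,\lambda}$, and let
$F_0\colon\B^{n_0}\to\widehat{\Gamma_0}$ be the scan of any surjection
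$\B^\lambda\to\Gamma_0$. For $1\le k\le L$, define
\[
F_k=\Phi_{\Gamma_k}\circ F_{k-1}\colon\B^{n_k}\to\widehat{\Gamma_k},
\qquad\text{where } n_k=(rm^2)^kn_0 .
\]

\begin{lemma}\label{lem:Fhard}
Each $F_k$ is monotone and $t^k$-hard.
\end{lemma}

\begin{proof}
The map $F_0$ is monotone by Corollary~\ref{cor:scan}. It takes every value in
$\Gamma_0$, so it is $1$-hard. For the inductive step, monotonicity follows from
Lemma~\ref{lem:gadget}, and hardness follows from Lemmas~\ref{lem:hardcomp}
and~\ref{lem:gadgethard}.
\end{proof}

\begin{lemma}\label{lem:Fpartition}
Each $F_k$ has an ordered subcube partition in which the parts with a proper
output have width at most $w^kn_0$, and all parts have width at most
$(1+km)w^kn_0$.
\end{lemma}

\begin{proof}
For $k=0$, use single points, listed by increasing Hamming weight.

For $k\ge1$, consider a part $P$ of the partition in
Lemma~\ref{lem:gadgetpartition}. Say that it fixes each cell $z$ of a set $J$ to
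the symbol $\sigma_z$. For each $z\in J$, choose a part $P_z$ of the partition
for $F_{k-1}$ with output $\sigma_z$. Requiring block $z$ to lie in $P_z$ for
all $z\in J$ defines a subcube on which $F_k$ is constant. Every input
determines exactly one choice of $P$ and $(P_z)_{z\in J}$, so these subcubes
form a partition.

List the subcubes according to the position of $P$, breaking ties
lexicographically by the positions of the parts $P_z$. Let $x\le y$. Since
$F_{k-1}$ is monotone, the outer part $P$ of $x$ comes no later than that of
$y$. If the outer parts are equal, then each $P_z$ of $x$ comes no later than
the corresponding part of $y$. The partition is therefore ordered.

If the output is proper, then $|J|\le w$ and every $\sigma_z$ is proper, so the
width is at most $w\cdot w^{k-1}n_0$. Otherwise, at most $rm^2\le mw$ of the
symbols $\sigma_z$ are proper and at most $w$ are improper. The width is then at
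most
\[
mw\cdot w^{k-1}n_0+w\cdot(1+(k-1)m)w^{k-1}n_0=(1+km)w^kn_0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:Fquantum}
For each $k$, we have $\Q_E(F_k)\le(1+km)(12w)^kn_0$.
\end{lemma}

\begin{proof}
Let $F_k^\flat$ be the map obtained from $F_k$ by replacing both improper
outputs with $*$. We first show that
\begin{equation}\label{eq:flat}
\Q_E(F_k^\flat)\le(12w)^kn_0 .
\end{equation}
For $k=0$, read the whole input. For $k\ge1$, consider the input to the top
gadget, whose cells hold the $F_{k-1}$-values of the blocks. The algorithms
$E_b$ of Lemma~\ref{lem:search} do not distinguish $\bot$ from $\top$, so they
only need an oracle for the $F_{k-1}^\flat$-values of the blocks.

By running $E_b$ reversibly, with $b$ in superposition, and then uncomputing, we
can negate the amplitudes of the good values of $b$ using $4w$ oracle calls.
Perform one Grover iteration on $[m]$ and measure $b$. Then run $E_b$, using at
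most $2w$ further calls, and return its output.

If there is a winner, exactly a quarter of the values are good. The measured
value is then good with certainty, and the output is the prize. If there is no
winner, the output is $*$ for every $b$. By Lemma~\ref{lem:gadget}, the
algorithm computes $F_k^\flat$ exactly. It makes at most $6w$ oracle calls, each
costing $2\Q_E(F_{k-1}^\flat)$ queries, and \eqref{eq:flat} follows by
induction.

To compute $F_k$ itself for $k\ge1$, follow the decision tree of
Lemma~\ref{lem:gadget}. When it asks for a cell, compute $F_{k-1}^\flat$ on the
corresponding block. Only if the result is $*$, also compute $F_{k-1}$ on that
block. The tree reads at most $rm^2\le mw$ cells, of which at most $w$ are
improper. Thus
\[
\Q_E(F_k)\le mw\,\Q_E(F_{k-1}^\flat)+w\,\Q_E(F_{k-1}).
\]
The lemma follows by induction from \eqref{eq:flat} and $\Q_E(F_0)\le n_0$.
\end{proof}

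It remains to extract a Boolean function and choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=n_L$. Define $f(x)=1$ if $F_L(x)\in\{1,\top\}$, and $f(x)=0$ if
$F_L(x)\in\{0,\bot\}$. The set $\{1,\top\}$ is upward closed in
$\widehat{\Gamma_L}$, so $f$ is monotone. Put
\[
K=(1+Lm)(24r)^Ln_0 .
\]
By Lemma~\ref{lem:Fhard}, an adversary can keep both values of $f$ possible as
long as fewer than $t^L$ queries have been made. Hence
\[
\D(f)\ge t^L=\frac{n}{(4r)^Ln_0}\ge\frac nK .
\]
By Lemmas~\ref{lem:Fpartition} and~\ref{lem:Fquantum}, both $\UC(f)$ and
$\Q_E(f)$ are at most
\[
(1+Lm)(12w)^Ln_0=Km^L\le K\sqrt n .
\]

Now take $s=\lceil L\log L\rceil$ and let $L\to\infty$. Since $m=2^s$,
$r=4s+1$, and $n_0\le6Lm^4$, we have
\[
\log K=O(s+L\log s)=O(L\log L)
\qquad\text{and}\qquad
\log n=\Theta(Ls)=\Theta(L^2\log L).
\]
It follows that $\log K=O(\sqrt{\log n\log\log n})$.
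\end{proof}

\subsection{Rank and collapsibility}

In both of the remaining proofs, $f$, $n$, and $K$ are as above.

\begin{proof}[Proof of Corollary~\ref{cor:cc}]
Let $\kappa=\lceil20\log n\rceil$. Define a Boolean function $g(u,y)$, where $u$
consists of $\kappa$ pairs of bits and $y$ has $2^\kappa$ bits, as follows. If
some pair of $u$ is $00$ or $11$, output the common bit of the first such pair.
Otherwise $u$ encodes an address $a\in\B^\kappa$, and the output is $y_a$. By
Corollary~\ref{cor:scan} and Lemma~\ref{lem:branch}, with the outputs $0$ and
$1$ of $g$ read as $\bot$ and $\top$, the function $g$ is monotone. Clearly
$\D(g)\le2\kappa+1$. Let $h=f\circ g$, which is also monotone.

Take a subcube partition for $f$ of width at most $K\sqrt n$. In each part,
replace every fixed bit by a leaf of the decision tree for $g$ with that output,
in all possible ways. This gives a subcube partition for $h$ of width at most
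$d=(2\kappa+1)K\sqrt n$. Each part contains at least a $2^{-d}$ fraction of the
inputs, so there are at most $2^d$ parts. The indicator of a part expands into
at most $2^d$ monomials, and a monomial evaluated at the bitwise AND of two
strings gives a matrix of rank one. Therefore
\[
\log\rank(h_\wedge)\le2d=n^{1/2+o(1)}.
\]

For the lower bound, restrict the inputs in each copy of $g$. Alice holds
$(u,1^{2^\kappa})$, where $u$ encodes an address $a$, and Bob holds
$(1^{2\kappa},y)$. The bitwise AND is $(u,y)$, and $g(u,y)=y_a$. Since
$2^\kappa\ge n^{20}$, the matrix of $h_\wedge$ contains that of
$f\circ\mathtt{IND}_{n^{20}}$ as a submatrix. Theorem~\ref{thm:lifting} gives
$\Dcc(h_\wedge)\ge n^{1-o(1)}$. The rank tends to infinity by \eqref{eq:LS}.
\end{proof}

For a monotone function $g$, recall that $\Delta_g$ consists of the sets whose
indicator vectors are $0$-inputs of $g$. An \emph{elementary collapse} of a
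simplicial complex removes two faces $\sigma\subsetneq\tau$, where $\sigma$ is
nonempty and $\tau$ is the only face strictly containing $\sigma$. A complex is
\emph{collapsible} if elementary collapses reduce it to a single vertex. The
following is a standard matching argument, as in discrete Morse theory
\cite{For98}.

\begin{proof}[Proof of Corollary~\ref{cor:top}]
By Lemma~\ref{lem:Fpartition}, $f$ has an ordered subcube partition of width at
most $K\sqrt n$. Restricting it and discarding the empty parts gives such a
partition for $g$. Since $g$ has more than $K\sqrt n$ variables, every part
leaves some variable unfixed.

In each part with output $0$, choose an unfixed variable $v$, and split the part
into pairs $(\sigma,\sigma\cup\{v\})$ with $v\notin\sigma$. Remove these pairs
from $\Delta_g$ one at a time. Process the parts from last to first, and within
a part, process the pairs in order of decreasing $|\sigma|$.

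Consider the moment at which $(\sigma,\sigma\cup\{v\})$ is to be removed. The
partition is ordered and all later parts are gone, so every remaining face that
contains $\sigma$ lies in the current part. Such a face belongs to a pair
$(\sigma',\sigma'\cup\{v\})$ with $\sigma'\supseteq\sigma$. If
$\sigma'\ne\sigma$, this pair has already been removed. Hence
$\sigma\cup\{v\}$ is the only remaining face that strictly contains $\sigma$,
and the removal is an elementary collapse whenever $\sigma\ne\emptyset$.

Since $g$ is monotone and non-constant, $\emptyset\in\Delta_g$. The empty set
lies in the first part, so the last pair is $(\emptyset,\{v\})$ for some $v$.
Stopping just before this pair leaves a single vertex.
\end{proof}

\phantomsection\end{document}
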